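\documentclass[11pt,letterpaper]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{open}[thm]{Open Question}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Fb}{\overline{\mathbb{F}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Rig}{\mathsf{Rig}}
\newcommand{\NR}{\mathrm{NR}}
\newcommand{\cc}[1]{\mathsf{#1}}
\DeclareMathOperator{\poly}{poly}

\begin{document}

\title[A natural proofs barrier via matrix rigidity]{A Natural Proofs Barrier for Exponential Arithmetic Circuit Lower Bounds via Matrix Rigidity}
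\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that algebraically natural proofs cannot give exponential lower bounds on general arithmetic circuits, assuming the hardness of learning parity with noise (LPN) at low noise rates. Let $N$ be the number of monomials. For every $\eps>0$, no nonzero test polynomial of size and degree $\poly(N)$ vanishes on all polynomials that have circuits of size $N^{\eps}$. This holds for multilinear polynomials, and for polynomials of degree $d$ in $n$ variables as soon as $n$ and $d$ exceed a constant depending on $\eps$. It answers, for exponential lower bounds, the question of whether an algebraic natural proofs barrier follows from a standard cryptographic assumption (Aaronson--Drucker; Forbes--Shpilka--Volk; Grochow--Kumar--Saks--Saraf). Known constructions from LPN reach only size $N^{1/2+\eps}$. The core of the proof is unconditional: an efficient test polynomial for such a circuit lower bound can be turned into an efficient test polynomial for matrix rigidity that beats the elementary bound by a polynomial factor. The corresponding question for merely super-polynomial lower bounds remains open.
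\end{abstract}

\maketitle

\section{Introduction}
A \emph{test polynomial} is a polynomial in the coefficients of an input polynomial. Grochow \cite{Gro} showed that most arithmetic circuit lower bounds work by exhibiting a space of test polynomials, a \emph{separating module}, that vanishes on all easy inputs. He also showed that implications between lower bounds come from maps along which separating modules can be pulled back. In this paper we use such pullbacks to limit what efficiently computable test polynomials can prove. We pull a test polynomial for circuits back to a test polynomial for matrix rigidity, where cryptography has something to say.

Let $N$ be the number of coefficients of the input. A nonzero test polynomial of size and degree $\poly(N)$ that vanishes on a class of easy inputs is an \emph{algebraically natural proof} against that class \cite{FSV,GKSS}. In the Boolean world, Razborov and Rudich \cite{RR} ruled out natural proofs against small circuits under standard cryptographic assumptions. Whether anything similar holds for arithmetic circuits was asked by Aaronson and Drucker \cite{AD} and formalized in \cite{FSV,GKSS}. The difficulty is that a pseudorandom function controls the \emph{values} of a circuit at some points, whereas a test polynomial sees all of its \emph{coefficients}. A recent discussion \cite[\S1.7]{Nar} still lists this as the missing ingredient.

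We prove the following for every $\eps>0$. Precise statements are in Section~\ref{sec:results}.
\begin{itemize}
\item Unconditionally, a natural proof against circuits of size $N^\eps$ yields a natural proof of matrix rigidity, for $n\times n$ matrices, rank $r=n^{\Omega(1)}$, and $n^2/r^{1-\delta}$ changed entries, where $\delta=\delta(\eps)>0$.
\item Consequently, if LPN in dimension $r$ is hard at noise rate $r^{\delta-1}$ for every $\delta>0$, then there is no natural proof against circuits of size $N^\eps$.
\end{itemize}
Both statements cover multilinear polynomials, where $N^\eps=2^{\eps n}$. They also cover degree $d$ in $n$ variables for all $n,d\ge d_0(\eps)$. Only polynomial hardness of LPN is needed. Over $\F_2$ the assumption is ordinary binary LPN.

The closest earlier results that we know of are these.
\begin{itemize}
\item Alekhnovich \cite{Ale} observed that hardness of noisy linear equations obstructs natural proofs of rigidity. Our passage from rigidity to LPN is his argument.
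\item Vaikuntanathan and Zamir \cite{VZ} and Braverman and Newman \cite{BN} built, from LPN, pseudorandom matrices with circuits of nearly linear size. Viewing a coefficient vector as a $\sqrt N\times\sqrt N$ matrix, this gives a barrier at size $N^{1/2+\eps}$. We know of no lower barrier for general circuits from a standard assumption.
\item Kumar, Ramya, Saptharishi and Tengse \cite{KRST} ruled out natural proofs against $\cc{VNP}$ if the permanent is exponentially hard. Their construction uses exponential sums, so it does not produce small circuits.
\item There are unconditional barriers for restricted test polynomials \cite{FSV} and for rank methods \cite{EGOW}. In the other direction, natural proofs exist once the coefficients of the input are restricted to be small integers \cite{CKRST}.
\end{itemize}

Our result falls short of the full question of \cite{FSV,GKSS}, which concerns circuits of size $\poly(n,d)$. We settle the version for size $N^\eps$. Proofs that $\cc{VP}\ne\cc{VNP}$ have recently been announced (see the references in \cite{She}). We do not use them, and make no claim about whether they are natural.

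Section~\ref{sec:defs} gives the definitions, an example, and the statements. Section~\ref{sec:closure} sets up a closure operation that lets us compose pullbacks. Section~\ref{sec:discussion} explains the proof and lists open questions. The proof itself is in Sections~\ref{sec:crossing} and~\ref{sec:circuits}, and the reduction to LPN is in Appendix~\ref{app:lpn}.

\subsection{Implications}
First, the barrier applies to every efficient test polynomial, whether or not it comes from the rank of a matrix. Under LPN, a separating module for an $N^\eps$ lower bound contains no nonzero element of polynomial size and degree. This includes the highest weight vectors studied in geometric complexity theory (compare \cite{BDGIL}).

Second, the barrier is already present in constant degree. Under LPN there is no constant $\eps>0$ such that natural proofs give lower bounds of $n^{\eps d}$ for all constant $d$. Some restriction on $d$ is needed, because the rank of the matrix of first derivatives proves a bound of $\Omega(n)=\Omega(N^{1/d})$.

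Third, the unconditional statement runs opposite to the familiar direction. Valiant \cite{Val} showed that rigidity implies circuit lower bounds. We show that a natural proof of a strong enough circuit lower bound implies a natural proof of rigidity.

\section{Definitions and a motivating example}\label{sec:defs}

\subsection{Test polynomials and their cost}
Fix a field $\F$, its algebraic closure $\Fb$, and a set $\Gamma\subseteq\F$ of permitted constants that contains $0$ and $\pm1$. Input objects have coordinates in $\Fb$, and circuits for \emph{input} polynomials may use any constants from $\Fb$. Circuits have fan-in two, and size counts gates.

\begin{defn}
Let $V=\Fb^N$. A \emph{test polynomial} on $V$ is a polynomial $P(v,u)$ over $\F$ in the coordinates $v$ of $V$ and, possibly, some auxiliary variables $u$. Its \emph{cost} is the larger of its degree and its circuit size with constants from $\Gamma$. It \emph{vanishes on} $X\subseteq V$ if $P(x,u)$ is the zero polynomial in $u$ for every $x\in X$. A \emph{natural proof against $X$} is a nonzero test polynomial that vanishes on $X$.
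\end{defn}

\begin{rmk}
The auxiliary variables let one circuit describe a whole vector space of test polynomials. For instance, if $X$ is invariant under a general linear group, then $P(g\cdot v)$, with the entries of $g$ as auxiliary variables, describes the module generated by $P$. Allowing them only strengthens a barrier. When $\Gamma=\F$ is infinite they can be replaced by constants, and we recover the definition of \cite{FSV,GKSS}.
\end{rmk}

\subsection{A first example: rigidity}
Let $\NR(n,r,s)$ be the set of $n\times n$ matrices that are the sum of a matrix of rank at most $r$ and a matrix with at most $s$ nonzero entries.

\begin{example}\label{ex:rigid}
Choose $\lfloor n/2r\rfloor^2$ disjoint blocks of size $2r\times2r$, and let $P$ be the product of their determinants. If $s<r\lfloor n/2r\rfloor^2$, then some block receives fewer than $r$ changes, and so has rank less than $2r$. Thus $P$ is a natural proof of cost $\poly(n)$ against $\NR(n,r,s)$, for $s$ about $n^2/4r$.
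\end{example}

Equations of polynomial \emph{degree} exist for much larger $s$ \cite{KV}, but they are not known to have small circuits. The following hypothesis says that Example~\ref{ex:rigid} cannot be improved by a polynomial factor.

\begin{defn}
For $\delta>0$, the hypothesis $\Rig(\delta)$ is the following statement. For every $c$, all sufficiently large $r$, and all $r\le n\le r^c$, there is no natural proof of cost at most $r^c$ against $\NR(n,r,n^2r^{\delta-1})$.
\end{defn}

The hypothesis depends on $\F$ and $\Gamma$, and gets stronger as $\delta$ decreases.

\begin{defn}
Let $p=p(r)$ be a sequence of primes with $\poly(r)$ bits. The \emph{low-noise LPN assumption over $\F_p$} says that for every $\delta>0$ and every $n=\poly(r)$, Boolean circuits of size $\poly(r)$ distinguish $(A,As+e)$ from $(A,b)$ with advantage only $r^{-\omega(1)}$. Here $A\in\F_p^{n\times r}$, $s\in\F_p^r$ and $b\in\F_p^n$ are uniform. The entries of $e$ are independent, and each is uniform with probability $r^{\delta-1}$ and zero otherwise.
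\end{defn}

Guessing $r$ noiseless equations takes time $\exp(O(r^\delta))\poly(r)$, and no polynomial-time attack is known. Binary LPN is used in cryptography at even lower noise rates \cite{BLSV}. For LPN over large fields see \cite{IPS,JLS}.

\subsection{Statement of the results}\label{sec:results}

\begin{thm}\label{thm:main}
For every $\eps>0$ there are $\delta>0$ and $d_0$ such that $\Rig(\delta)$ implies the following. For every $c$ and all sufficiently large $N$, there is no natural proof of cost at most $N^c$ against the polynomials with circuits of size at most $N^\eps$, in either of these spaces:
\begin{enumerate}
\item multilinear polynomials in $n$ variables, where $N=2^n$;
\item polynomials of degree at most $d$ in $n$ variables, where $n,d\ge d_0$ and $N=\binom{n+d}{d}$.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:lpn}
$\Rig(\delta)$ holds for every $\delta>0$ in each of the following cases:
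\begin{enumerate}
\item $\F=\Gamma=\F_p$ for a fixed prime $p$, assuming low-noise LPN over $\F_p$;
\item $\F=\Q$ and $\Gamma=\{0,\pm1\}$, assuming low-noise LPN over every sequence of primes;
\item $\F=\Gamma=\C$, under the same assumption and the Generalized Riemann Hypothesis.
\end{enumerate}
\end{thm}

Together, the two theorems give the barrier for every $\eps>0$.

\section{On closure with respect to cheap test polynomials}\label{sec:closure}
The Zariski closure of a set consists of the points that no test polynomial separates from it. We need the analogous notion for test polynomials of polynomial cost.

\subsection{Pulling back}
From now on all spaces, sets and maps are sequences indexed by an integer $q\to\infty$, and ``constant'' means independent of $q$. A \emph{generator} is a polynomial map between spaces of dimension $\poly(q)$ that has degree $\poly(q)$ and has circuits of size $\poly(q)$ with constants $0,\pm1$. A set is \emph{parametrized} if it is the image of a generator. We write $X+Y=\{x+y: x\in X,\ y\in Y\}$.

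\begin{defn}
For $X,Y\subseteq V$, write $X\preceq Y$ if for every $c$ and all sufficiently large $q$, every test polynomial of cost at most $q^c$ that vanishes on $Y$ also vanishes on $X$.
\end{defn}

Thus $V\preceq Y$ says that there is no natural proof of polynomial cost against $Y$.

\begin{fact}\label{fact:closure}
\ 
\begin{enumerate}
\item If $X\subseteq Y$ then $X\preceq Y$, and $\preceq$ is transitive.
\item If $X\preceq Y$ in $V$ and $\varphi\colon V\times W\to V'$ is a generator, then $\varphi(X\times W)\preceq\varphi(Y\times W)$.
\item If $X\preceq Y$ and $X'\preceq Y'$, and these sets are parametrized, then $X+X'\preceq Y+Y'$.
\end{enumerate}
\end{fact}

\begin{proof}
(1) is immediate. For (2), suppose that $P$ has polynomial cost and vanishes on $\varphi(Y\times W)$. Regard the coordinates of $W$ as auxiliary variables. Then $P\circ\varphi$ is a test polynomial on $V$ of polynomial cost that vanishes on $Y$, and hence on $X$. For (3), apply (2) with $W$ the parameter space of $X'$ to get $X+X'\preceq Y+X'$. In the same way $Y+X'\preceq Y+Y'$.
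\end{proof}

\subsection{Flattenings}
A \emph{leg} $t$ is a coordinate space $V_t$ of dimension $q^{m(t)}$, where the \emph{mass} $m(t)$ is a constant nonnegative integer. For a constant-size set $L$ of legs and a constant integer $a\ge0$, put
\[
m(L)=\sum_{t\in L}m(t),\qquad V_L=\bigotimes_{t\in L}V_t,\qquad V_{L,a}=V_L\otimes\Fb^{\,q^a}.
\]
We think of an element of $V_{L,a}$ as a list of $q^a$ tensors in $V_L$, and call the last index the \emph{list index}.

For $B\subseteq L$, the \emph{flattening on $B$} of $T\in V_{L,a}$ is the matrix whose rows are indexed by the indices in $B$, and whose columns are indexed by all the others, including the list index. Define
\[
Z_{L,a}(B,b)=\{T\in V_{L,a}:\text{the flattening of $T$ on $B$ has rank at most }q^b\}.
\]
This is the zero set of a module of minors, like the one behind the partial derivatives method \cite[\S2.3]{Gro}.

Let $L/B$ be obtained from $L$ by replacing the legs in $B$ with one new leg of mass $b$; the value of $b$ will be clear from context. For $Q\in V_{B,b}$ and $T'\in V_{L/B,a}$, let $Q\cdot T'\in V_{L,a}$ be the contraction of the list index of $Q$ with the new leg of $T'$. The tensors $Q\cdot T'$ are exactly the elements of $Z_{L,a}(B,b)$, so this set is parametrized. For $X\subseteq V_{B,b}$, write
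\[
X^{\uparrow}=\{Q\cdot T':Q\in X,\ T'\in V_{L/B,a}\}\subseteq V_{L,a}.
\]

\begin{fact}\label{fact:lift}
We have $V_{B,b}^\uparrow=Z_{L,a}(B,b)$ and $(X+Y)^\uparrow\subseteq X^\uparrow+Y^\uparrow$. If $X\preceq Y$ then $X^\uparrow\preceq Y^\uparrow$. If $B'\subseteq B$ then $Z_{B,b}(B',b')^\uparrow\subseteq Z_{L,a}(B',b')$.
\end{fact}

\begin{proof}
The first claim is the parametrization above, the second is linearity in $Q$, and the third is Fact~\ref{fact:closure}(2). For the last, contraction with $T'$ applies a linear map to the list index of $Q$, and this cannot increase the rank of a flattening on $B'$.
\end{proof}

\section{Discussion and future directions}\label{sec:discussion}

\subsection{Why the proof works}
A tensor of low rank in one fixed flattening is caught by minors. Any barrier must therefore add together tensors that have low rank in \emph{different} flattenings. The proof has three stages.

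The first stage treats two flattenings whose row sets overlap (Proposition~\ref{prop:cross}). We degenerate the test polynomial by rescaling coordinates. In the limit, one summand keeps its low rank, while the other can become an almost arbitrary sparse matrix. The rescaling is the one Strassen used to degenerate matrix multiplication to many independent products \cite{Str}. Passing to the lowest-order term of a test polynomial is a standard device, used for example in \cite{AF}. We then take a product over permuted copies, in the spirit of Grochow's products of test modules \cite[\S5.1]{Gro}, and obtain an equation for all non-rigid matrices.

The second stage iterates this until every remaining flattening involves only a small block of legs (Proposition~\ref{prop:compress}). The intermediate objects are large, but they occur only in the argument and are never computed by the final circuit. If there are $R$ legs, each small block has its mass reduced by a fraction $\Omega(1/\log R)$.

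The third stage repeats the second at geometrically growing scales. The total mass shrinks by a factor $1-\Omega(1/v)$ at the $v$-th scale from the top. The harmonic series diverges, so the mass eventually drops below any fixed fraction of its initial value. It is essential here that the second stage loses only a logarithm.

\subsection{Depth four}
The known depth reductions \cite{AV,Tav} convert a circuit of size $s$ for a form of degree $D$ into a homogeneous depth 4 circuit with bottom fan-in $t$ and top fan-in $(sD)^{O(D/t)}$, for any $1\le t\le D$. Apply this to the forms in Theorem~\ref{thm:tensor}, with $t=\lceil\sqrt\eps D\rceil$. The resulting circuits have size $w^{O(\sqrt\eps D)}$. So for set-multilinear forms, the barrier holds even against homogeneous depth 4 circuits.

\subsection{What remains}
The degree $d_0$ that our proof gives is doubly exponential in a power of $1/\eps$, and we have not tried to optimize it.

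\begin{open}
Does low-noise LPN rule out natural proofs against circuits of size $\poly(n,d)$? Does it at least rule them out against size $\exp((\log N)^{0.99})$ in the multilinear case?
\end{open}

\begin{open}
Can the noise rate $r^{\delta-1}$ be raised to $r^{-1/2}$, or to a constant?
\end{open}

Degeneration is available for test polynomials but not for arbitrary algorithms. We therefore obtain hitting sets, and do not claim that any distribution on our circuits is pseudorandom against Boolean distinguishers.

\section{Test polynomials for crossing flattenings yield test polynomials for rigidity}\label{sec:crossing}

\begin{prop}\label{prop:cross}
Let $L=\{O,J,K\}$ be three legs of masses $o\ge0$ and $j\ge k\ge1$. Let $0\le\gamma\le k$ and $a\ge o+2k$ be integers. Assume $\Rig(\delta)$ for some $\delta\le1/(2(j+k))$. Then
\[
V_{L,a}\ \preceq\ Z_{L,a}(\{J,K\},\,j+k-\gamma)\ +\ Z_{L,a}(\{O,J\},\,a-k+\gamma+2).
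\]
\end{prop}

When $o=0$, the right-hand side has the shape of the rank support learning problem of \cite{GHPT}. We do not use the hardness of that problem.

\begin{proof}
Suppose that for arbitrarily large $q$, a nonzero test polynomial $P$ of cost $\poly(q)$ vanishes on the right-hand side. Put
\[
r=q^{j+k-\gamma}\ge q,\qquad u=q^{a-o-2k+\gamma+1}\ge q .
\]
Index $O$ by $i\in[q^o]$, index $J$ by $(x,x')\in[q^k]\times[q^{j-k}]$, index $K$ by $y\in[q^k]$, and write the list index as $(l,l')\in[q^o]\times[q^{a-o}]$. Identify a tensor with its flattening on $\{J,K\}$. This matrix is divided into \emph{blocks}, one for each $(x,y;i,l)$. A block has $q^{j-k}$ rows, indexed by $x'$, and $q^{a-o}$ columns, indexed by $l'$.

\medskip\noindent\emph{Step 1: degeneration.}
Let $z$ be an indeterminate and let $\omega=2il+2xy$. Write $z^\omega M$ for the result of multiplying each entry of $M$ by $z^\omega$. This rescaling is invertible over $\F(z)$, so
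\[
P(z^\omega M)=z^hP_0(M)+(\text{higher powers of }z)
\]
for some nonzero test polynomial $P_0$ and some $h\le\poly(q)$. Computing the coefficients of $z^0,\dots,z^h$ at every gate shows that $P_0$ has cost $\poly(q)$, with no new constants.

We claim that $P_0$ vanishes at $M=M_1+M_2$ whenever $M_1$ has rank at most $r$ and every block of $M_2$ has rank at most $u$. Write the block $(x,y;i,l)$ of $M_2$ as
\[
\sum_{\nu=1}^u f_{x,y,i,l,\nu}(x')\,g_{x,y,i,l,\nu}(l'),
\]
and let $f$ and $g$ be zero when a subscript is out of range. For integers $|\alpha|<q^o$, $|\beta|<q^k$ and $1\le\nu\le u$, define
\begin{align*}
F_{\alpha\beta\nu}(i,x,x')&=z^{(i+\alpha)^2+(x+\beta)^2}\,f_{x,\,x+\beta,\,i,\,i+\alpha,\,\nu}(x'),\\
G_{\alpha\beta\nu}(y,l,l')&=z^{l^2-2\alpha l+y^2-2\beta y}\,g_{y-\beta,\,y,\,l-\alpha,\,l,\,\nu}(l').
\end{align*}
The exponent of $z$ in the product of these two entries is
\[
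\omega+(i+\alpha-l)^2+(x+\beta-y)^2 .
\]
It is at least $\omega$, with equality exactly when $\alpha=l-i$ and $\beta=y-x$. Hence $T_2(z)=\sum_{\alpha,\beta,\nu}F_{\alpha\beta\nu}\otimes G_{\alpha\beta\nu}$ has the form $z^\omega M_2(z)$, where $M_2(z)$ is polynomial in $z$ and $M_2(0)=M_2$. For each nonzero value of $z$, the flattening of $T_2(z)$ on $\{O,J\}$ has rank at most
\[
4q^{o+k}u=4q^{a-k+\gamma+1}\le q^{a-k+\gamma+2}.
\]
The matrix $z^\omega M_1$ is obtained from $M_1$ by scaling rows by $z^{2xy}$ and columns by $z^{2il}$, so it has rank at most $r$. Therefore $P(z^\omega(M_1+M_2(z)))=0$ for every nonzero $z\in\Fb$, and hence identically in $z$. The coefficient of $z^h$ is $P_0(M_1+M_2)$, which proves the claim.

\medskip\noindent\emph{Step 2: a product over permuted copies.}
Let $n=\max(q^{j+k},q^{o+a})$ and $s=n^2r^{\delta-1}$. Choose uniformly random injections $\pi$ and $\pi'$ of our row set and our column set into $[n]$. For an $n\times n$ matrix $M$, let $M^{\pi,\pi'}$ be the corresponding submatrix.

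Fix $E\subseteq[n]^2$ with $|E|\le s$. Call $(\pi,\pi')$ \emph{good for $E$} if no block contains $u$ positions of $E$ in distinct rows and columns. Any $u$ given positions in distinct rows and columns all land in a given block with probability at most $(q^{j-k}q^{a-o}/n^2)^u$. Since $r^\delta\le\sqrt q$,
\[
\frac{s\,q^{j-k}q^{a-o}}{n^2}=r^\delta q^{a-o-2k+\gamma}\le\frac u{\sqrt q}.
\]
Using $\binom{|E|}u\le(\mathrm e s/u)^u$, the pair fails to be good with probability at most $q^{2k+2o}(\mathrm e/\sqrt q)^u$. This is less than $1/2$ for large $q$.

Take $n^2+1$ independent pairs. There are at most $2^{n^2}$ sets $E$, so for some outcome every $E$ with $|E|\le s$ has a good pair among them. Fix such an outcome and let
\[
R(M)=\prod_{(\pi,\pi')}P_0(M^{\pi,\pi'}).
\]
This is a nonzero test polynomial of cost $\poly(q)$.

Let $M=M_1+M_2$, where $M_1$ has rank at most $r$ and $M_2$ is supported on a set $E$ of size at most $s$. For a pair that is good for $E$, every term of every $u\times u$ minor of every block of $M_2^{\pi,\pi'}$ is zero. So these blocks have rank less than $u$, and that factor of $R(M)$ vanishes by Step~1. Thus $R$ is a natural proof against $\NR(n,r,s)$. Since $q\le r\le n\le\poly(q)$, this contradicts $\Rig(\delta)$.
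\end{proof}

We will use the proposition in the following form. It starts from a set $P$ of legs on which the rank is already bounded. A further leg is either \emph{absorbed} into $P$, at a saving of $\gamma$, or \emph{eliminated} into the list index, at a price of $\gamma+2$.

\begin{cor}\label{cor:step}
Let $P\subseteq L$, and let $K\in L\setminus P$ be a leg of mass $k\ge1$. Let $a,b,\gamma$ be integers with
\[
0\le\gamma\le k\le b\le m(P),\qquad m(L)-a\le m(P)-k .
\]
Assume $\Rig(\delta)$ for some $\delta\le1/(2m(L))$. Then
\[
Z_{L,a}(P,b)\ \preceq\ Z_{L,a}(P\cup\{K\},\,b+k-\gamma)\ +\ Z_{L\setminus\{K\},\,a-k+\gamma+2}(P,b)^\uparrow .
\]
\end{cor}

\begin{proof}
Write the elements of $Z_{L,a}(P,b)$ as $Q\cdot T'$ with $T'\in V_{L/P,a}$. Let $J$ be the new leg of $L/P$, of mass $b$. Regard the legs outside $P\cup\{K\}$ as a single leg $O$, of mass $o=m(L)-m(P)-k$. The hypothesis gives $a\ge o+2k$, so Proposition~\ref{prop:cross} applies to $V_{L/P,a}$. By Fact~\ref{fact:closure}(2), it is enough to examine $Q\cdot T'$ when $T'$ lies in one of the two summands of the proposition.

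If $T'$ has rank at most $q^{b+k-\gamma}$ on $\{J,K\}$, then $Q\cdot T'$ has rank at most $q^{b+k-\gamma}$ on $P\cup\{K\}$. If $T'$ has rank at most $q^{a'}$ on $\{O,J\}$, where $a'=a-k+\gamma+2$, then $T'=U\cdot H$ with $U\in V_{\{O,J\},a'}$. In that case $Q\cdot T'=(Q\cdot U)\cdot H$, and $Q\cdot U\in Z_{L\setminus\{K\},a'}(P,b)$.
\end{proof}

\section{Test polynomials for circuits yield test polynomials for crossing flattenings}\label{sec:circuits}

\subsection{Compressing one small block}
Fix an integer $I\ge0$, put $\theta=1/(15I+24)$, and fix an integer $\mu\ge3/\theta^2$. Call $(B,b)$ a \emph{small compression} if $B$ is a nonempty set of legs with
\[
m(B)\le80\mu,\qquad b=\lfloor(1-\theta)m(B)\rfloor .
\]
Call a parametrized set $X\subseteq V_{L,a}$ \emph{compressible} if $X\preceq\sum_\nu Z_{L,a}(B_\nu,b_\nu)$ for some constant number of small compressions $(B_\nu,b_\nu)$, with repetitions allowed. By Facts~\ref{fact:closure} and~\ref{fact:lift}, compressibility is preserved by sums, by $X\mapsto X^\uparrow$, and by passing from $Y$ to any parametrized $X\preceq Y$.

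\begin{prop}\label{prop:compress}
Let $L$ be a nonempty set of legs with masses in $[\mu,2\mu]$. Suppose that $m(L)\le80\mu(4/3)^I$ and $a\le\frac78m(L)$. Assume $\Rig(\delta)$ for some $\delta\le1/(2m(L))$. Then $V_{L,a}$ is compressible.
\end{prop}

\begin{proof}
Define
\[
x_I=8,\qquad x_i=\bigl(1+\tfrac14(3/4)^i\bigr)x_{i+1}+5\quad(0\le i<I).
\]
The product of the factors $1+\frac14(3/4)^i$ is at most $\mathrm e$, so $x_0\le3(8+5I)=1/\theta$. Put $\theta_i=1/x_i$ and $\ell_i=80\mu(4/3)^i$. Then $\theta\le\theta_0\le\dots\le\theta_I=1/8$. We prove the following by induction on $i$, for all nonempty subsets $L$ of the given set of legs:
\begin{equation}\label{eq:ind}
\text{if $m(L)\le\ell_i$ and $a\le(1-\theta_i)m(L)$, then $V_{L,a}$ is compressible.}
\end{equation}
The case $i=I$ is the proposition. For $i=0$, we have $V_{L,a}=Z_{L,a}(L,\lfloor(1-\theta)m(L)\rfloor)$, which is given by a small compression.

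Assume \eqref{eq:ind} for $i$, and consider $i+1$. Write $\ell=m(L)$. We may assume that $\ell_i<\ell\le\ell_{i+1}$. We may also assume that $a=\lfloor(1-\theta_{i+1})\ell\rfloor$, because $V_{L,a'}=V_{L,a}^\uparrow$ whenever $a'\le a$. Put $g=\ell-a$. Choose a minimal $P_0\subseteq L$ whose mass $p_0$ is at least $g+2\mu$. Then
\begin{equation}\label{eq:p0}
p_0<g+4\mu\le\theta_{i+1}\ell+5\mu,\qquad\text{and so}\qquad p_0+2\mu<\tfrac\ell8+\tfrac{7\ell}{80}<\tfrac\ell2 .
\end{equation}
Put $\eta=\theta_i\bigl(1+4\theta_{i+1}+\frac14(3/4)^i\bigr)$. We have
\begin{equation}\label{eq:eta}
\theta_i\Bigl(1+\frac{4p_0}{\ell}\Bigr)\le\eta,\qquad\eta+\frac3\mu\le\theta_{i+1}.
\end{equation}
The first inequality follows from \eqref{eq:p0} and $20\mu/\ell_i=\frac14(3/4)^i$. The second, multiplied by $x_ix_{i+1}$, reads
\[
\bigl(1+\tfrac14(3/4)^i\bigr)x_{i+1}+4+3x_ix_{i+1}/\mu\le x_i .
\]
This holds by the definition of $x_i$, because $3x_ix_{i+1}\le3/\theta^2\le\mu$.

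A \emph{position} is a tuple $(L',P,a',b)$ with $P_0\subseteq P\subseteq L'\subseteq L$ that satisfies the following conditions, where $\alpha=m(P)-p_0$ is the mass absorbed so far:
\begin{enumerate}
\item[(i)] $p_0\le b\le m(P)-\eta\alpha$;
\item[(ii)] $\theta_{i+1}m(L')\le m(L')-a'\le g$;
\item[(iii)] $\alpha<\ell/4+2\mu$.
\end{enumerate}
We claim that $Z_{L',a'}(P,b)$ is compressible for every position. This suffices, because $(L,P_0,a,p_0)$ is a position and $Z_{L,a}(P_0,p_0)=V_{L,a}$. We use induction on $|L'\setminus P|$. Let $\beta=\ell-m(L')$ be the mass eliminated so far.

\smallskip\noindent\emph{Case 1: $\beta\ge\ell/4$.} Then $m(L')\le3\ell/4\le\ell_i$, and $a'\le(1-\theta_i)m(L')$ by (ii). So the whole space $V_{L',a'}$ is compressible by \eqref{eq:ind}.

\smallskip\noindent\emph{Case 2: $\alpha\ge\ell/4$.} By (iii) and \eqref{eq:p0}, $m(P)<3\ell/4\le\ell_i$. By \eqref{eq:eta},
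\[
\eta\alpha\ge\theta_i\bigl(\alpha+4p_0\alpha/\ell\bigr)\ge\theta_i(\alpha+p_0)=\theta_i\,m(P).
\]
Hence $b\le(1-\theta_i)m(P)$ by (i), and $V_{P,b}$ is compressible by \eqref{eq:ind}. So is $Z_{L',a'}(P,b)=V_{P,b}^\uparrow$.

\smallskip\noindent\emph{Case 3: $\alpha,\beta<\ell/4$.} Then $m(L'\setminus P)=\ell-\beta-\alpha-p_0>0$. Choose a leg $K\in L'\setminus P$, of mass $k\in[\mu,2\mu]$, and let $\gamma=\lceil\eta k\rceil$. By \eqref{eq:eta},
\[
\gamma+2\le(\eta+3/\mu)k\le\theta_{i+1}k\le k .
\]
Also $k\le2\mu\le p_0\le b\le m(P)$, and $m(L')-a'\le g\le p_0-2\mu\le m(P)-k$. So Corollary~\ref{cor:step} applies. It reduces the claim to the two tuples
\[
(L',\ P\cup\{K\},\ a',\ b+k-\gamma)\qquad\text{and}\qquad(L'\setminus\{K\},\ P,\ a'-k+\gamma+2,\ b).
\]
The first is a position, because $\eta k\le\gamma\le k$ and $\alpha<\ell/4$. The second is a position, because $m(L')$ drops by $k$ while $m(L')-a'$ drops by $\gamma+2\le\theta_{i+1}k$. In both, $|L'\setminus P|$ is smaller.
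\end{proof}

\subsection{Compressing at every scale}
We now take $a=0$ and drop it from the notation. An element of $V_\Omega$ is regarded as a multilinear form, with one group of variables for each leg in $\Omega$.

\begin{defn}
The \emph{$\sigma$-trees} for a set of legs $\Omega$ are the parametrized subsets of $V_\Omega$ built by a constant number of applications of these rules.
\begin{enumerate}
\item If $m(\Omega)\le\sigma$, then $V_\Omega$ is a $\sigma$-tree.
\item If $B\subseteq\Omega$ is nonempty, $b\le m(B)\le\sigma$, and $X$ is a $\sigma$-tree for $\Omega/B$, then $\{Q\cdot T':Q\in V_{B,b},\ T'\in X\}$ is a $\sigma$-tree.
\end{enumerate}
We call $\Omega$ \emph{$\sigma$-reducible} if $V_\Omega\preceq X_1+\dots+X_t$ for a constant number of $\sigma$-trees $X_\nu$.
\end{defn}

Every form in a $\sigma$-tree has a circuit of size $O(q^{2\sigma})$. Indeed, in rule (2) we compute the $q^b$ forms of $Q$ from their at most $q^\sigma$ monomials, and feed them to the circuit for $T'$. Facts~\ref{fact:closure}(2) and (3) give the following.

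\begin{fact}\label{fact:reduce}
Suppose that $V_\Omega\preceq\sum_\nu Z_\Omega(B_\nu,b_\nu)$, with a constant number of terms and $b_\nu\le m(B_\nu)\le\sigma$. If every $\Omega/B_\nu$ is $\sigma$-reducible, then so is $\Omega$.
\end{fact}

As a special case, $V_\Omega=Z_\Omega(B,m(B))$, so we may always merge legs of total mass at most $\sigma$ into a single leg.

\begin{lem}\label{lem:scale}
Let $I,\theta,\mu$ be as in Proposition~\ref{prop:compress}, and let $\sigma\ge80\mu$. Let $\Omega$ be a set of legs of mass at most $2\mu$ each, with $80\mu<m(\Omega)\le80\mu(4/3)^I$. Assume $\Rig(\delta)$ for some $\delta\le1/(2m(\Omega))$. Suppose that every set of legs of mass at most $80\mu$ each, and of total mass at most $(1-\theta/3)m(\Omega)$, is $\sigma$-reducible. Then $\Omega$ is $\sigma$-reducible.
\end{lem}

\begin{proof}
Merge pairs of legs of mass less than $\mu$ until at most one such leg remains. Call that leg \emph{used}, and call the others \emph{fresh}. The fresh legs have masses in $[\mu,2\mu]$.

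Let $L$ be the current set of fresh legs and $U$ the current set of used legs. While $L\ne\emptyset$ and $m(U)\le\frac78m(L)$, apply Proposition~\ref{prop:compress} to $L$, with $V_U$ in the role of the list index. By Fact~\ref{fact:reduce}, it is enough to treat each configuration obtained by replacing a block $B\subseteq L$ with a leg of mass $\lfloor(1-\theta)m(B)\rfloor$. Call this new leg used. The number of fresh legs decreases each time, so every branch stops after a constant number of steps.

Consider a branch that has stopped, and let $Y=m(\Omega)-m(L)$ be the original mass of the legs that are no longer fresh. Then $Y\ge m(U)\ge\frac78m(L)$, so $Y\ge\frac7{15}m(\Omega)$. The blocks that were compressed had total mass at least
\[
Y-\mu\ge\bigl(\tfrac7{15}-\tfrac1{80}\bigr)m(\Omega)\ge\tfrac13m(\Omega).
\]
Each lost at least a $\theta$ fraction of its mass. So the final configuration has total mass at most $(1-\theta/3)m(\Omega)$, and its legs have mass at most $80\mu$. It is $\sigma$-reducible by hypothesis.
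\end{proof}

\begin{thm}\label{thm:tensor}
For every $\eps>0$ and all sufficiently large $E$, there are constants $\delta>0$ and $C$ such that $\Rig(\delta)$ implies the following, with $D=40^E$. For every $c$ and all sufficiently large $w$, there is no natural proof of cost at most $w^c$ against the multilinear forms in $(\Fb^{\,w})^{\otimes D}$ that have circuits of size at most $Cw^{\eps D}$.
\end{thm}

\begin{proof}
Choose $h\ge1$ with $160\cdot40^{-h}\le\eps$. Let $E>h$ be large enough that
\begin{equation}\label{eq:harmonic}
\prod_{v=h+1}^{E}\Bigl(1-\frac1{660v}\Bigr)\le80\cdot40^{-h}.
\end{equation}
This is possible because the harmonic series diverges. Put
\[
\mu_0=3(220E)^2,\qquad\ell=D\mu_0,\qquad\delta=\frac1{2\ell},\qquad\sigma=80\cdot40^{-h}\ell .
\]
For $0\le e\le E-h$, put
\[
\mu_e=40^e\mu_0,\qquad\lambda_e=\ell\prod_{v=E-e+1}^{E}\Bigl(1-\frac1{660v}\Bigr).
\]
Note that $\sigma=80\mu_{E-h}$. We show, by downward induction on $e$, that every set $\Omega$ of legs of mass at most $2\mu_e$ each, with $m(\Omega)\le\lambda_e$, is $\sigma$-reducible.

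For $e=E-h$, inequality \eqref{eq:harmonic} gives $m(\Omega)\le\sigma$, so $V_\Omega$ is itself a $\sigma$-tree. Now let $e<E-h$. We may assume $m(\Omega)>80\mu_e$, since otherwise $m(\Omega)\le\sigma$ again. Put $v=E-e$ and apply Lemma~\ref{lem:scale} with $\mu=\mu_e$ and $I=13v$. Its conditions hold:
\begin{itemize}
\item $m(\Omega)\le\ell=40^v\mu_e\le(4/3)^{13v}\mu_e$;
\item $\theta=1/(195v+24)\ge1/(220v)$, so $\mu_e\ge\mu_0\ge3/\theta^2$;
\item $80\mu_e=2\mu_{e+1}$ and $(1-\theta/3)\lambda_e\le\lambda_{e+1}$, so the induction hypothesis covers the smaller configurations.
\end{itemize}

Taking $e=0$, a set of $D$ legs of mass $\mu_0$ is $\sigma$-reducible. Hence there is no natural proof of cost $\poly(q)$ against the forms in $(\Fb^{\,q^{\mu_0}})^{\otimes D}$ that have circuits of size $O(q^{2\sigma})$, and $q^{2\sigma}\le(q^{\mu_0})^{\eps D}$.

For general $w$, take $q=\lceil w^{1/\mu_0}\rceil$, so that $w\le q^{\mu_0}=O(w)$. Setting the extra variables to zero is a surjective linear map on forms that does not increase circuit size. A natural proof for $w$ would pull back along it to a natural proof for $q^{\mu_0}$.
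\end{proof}

\subsection{Other spaces of polynomials}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:tensor} with $\eps/8$ in place of $\eps$ and with $D\ge16/\eps$, and put $d_0=D$. In each case we give a surjective linear map $\varphi$ from $(\Fb^{\,w})^{\otimes D}$ onto the space of polynomials. It has a $0/1$ matrix, and $N\le w^D$. We check that, for large $N$, it sends forms with circuits of size $O(w^{\eps D/8})$ to polynomials with circuits of size at most $N^\eps$. A natural proof $P$ of cost $\poly(N)$ would then give the natural proof $P\circ\varphi$ of cost $\poly(w)$, contradicting Theorem~\ref{thm:tensor}.

(1) Split the variables into $D$ groups of size at most $\lceil n/D\rceil$, and let $w=2^{\lceil n/D\rceil}$. The map $\varphi$ substitutes the multilinear monomials of the $t$-th group for the variables of the $t$-th leg, and sets any leftover variables to zero. The resulting circuit has size $O(w^{\eps D/8}+w)=O(N^{\eps/8})$.

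(2) Let $h=D/2$, $n'=\lceil n/h\rceil$ and $d'=\lceil d/h\rceil$. Split the variables into $h$ groups of size at most $n'$. Let $\mathcal M$ be the set of monomials of degree at most $d'$ that use variables from only one group, and let $w=|\mathcal M|$. Every monomial of degree at most $d$ is a product of $D$ elements of $\mathcal M$. To see this, first split it by groups, and then cut each part into pieces of degree at most $d'$; this makes at most $h+d/d'\le D$ pieces, and $1\in\mathcal M$. The map $\varphi$ substitutes the elements of $\mathcal M$ for the variables of each leg, and then discards all terms of degree greater than $d$. It is surjective, and $N\le w^D$.

Since $n,d\ge h$, we have $(D/4)n'\le n$ and $(D/4)d'\le d$. Therefore
\[
\binom{n'+d'}{d'}^{D/4}\le\binom{(D/4)(n'+d')}{(D/4)d'}\le N,
\]
and so $w=O(N^{4/D})$. Also $N\ge\binom{D+d}{D}\ge(d/D)^D$, so $d=O(N^{1/D})$. Computing $\mathcal M$ takes $O(wd)$ gates. Keeping only the homogeneous components of degree at most $d$ multiplies the size by $O(d^2)$. The total is
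\[
O\bigl(N^{2/D}(N^{\eps/2}+N^{5/D})\bigr)=O(N^{5\eps/8}).\qedhere
\]
\end{proof}

\appendix
\section{Proof that LPN implies the rigidity hypothesis}\label{app:lpn}

\begin{proof}[Proof of Theorem~\ref{thm:lpn}]
Suppose that $\Rig(\delta)$ fails. Then for some $c$ and infinitely many $r$, there is a natural proof $P$ of cost at most $r^c$ against $\NR(n,r,s)$, where $n\le r^c$ and $s=n^2r^{\delta-1}$.

(1) We give the argument for any prime $p$ with $\poly(r)$ bits. Let $f=\lceil\log_2(10r^c)\rceil$. Take LPN with noise rate $r^{\delta/2-1}$. By a hybrid argument over columns, the $n\times nf$ matrix $AS+E$ is indistinguishable from uniform. Here $S$ is uniform, and the columns of $E$ are independent noise vectors. Fix a basis of $\F_{p^f}$ over $\F_p$, and read each group of $f$ columns as one column over $\F_{p^f}$. This gives an $n\times n$ matrix $M$.

In the LPN case, $AS$ becomes a matrix of rank at most $r$ over $\F_{p^f}$. By Markov's inequality, the noise has at most $s$ nonzero entries with probability at least $1-fr^{-\delta/2}$. So $P(M,u)=0$ with probability $1-o(1)$, for all values of the auxiliary variables $u$. In the uniform case, if $u$ is also uniform over $\F_{p^f}$, then $P(M,u)\ne0$ with probability at least $9/10$, by the Schwartz--Zippel lemma. Evaluating $P$ takes a Boolean circuit of size $\poly(r)$. This contradicts the assumption.

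(2) Now $P$ has integer coefficients, of absolute value at most $2^{2^{\poly(r)}}$. Hence some prime $p$ with $\poly(r)$ bits does not divide all of them. For each support of size at most $s$, the polynomial $P(AS+E,u)$ is identically zero. Here $A$ and $S$ are $n\times r$ and $r\times n$ matrices of variables, and $E$ is a matrix of variables on that support. These identities persist modulo $p$. So $P$ modulo $p$ is a natural proof over $\F_p$, and the argument of (1) applies.

(3) We use the following theorem of B\"urgisser \cite[Thm.~4.1]{Bur}, which assumes the Generalized Riemann Hypothesis. Consider a system of integer polynomial equations in $t$ variables, each of degree at most $\Delta\ge t$ and with coefficients whose absolute values sum to at most $W$. If it is solvable over $\C$, then it is solvable modulo at least
\[
\pi(x)/\Delta^{O(t)}-\sqrt x\,\log(Wx)
\]
primes $p\le x$, where $\pi$ is the prime counting function.

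Replace the constants in the circuit for $P$ by unknowns, and add one more unknown $y$. Write down equations saying that
\begin{itemize}
\item all the identities in (2) hold;
\item all coefficients of $P$ of degree greater than $r^c$ vanish; and
\item $y$ times one chosen nonzero coefficient of $P$ equals $1$.
\end{itemize}
This system is solvable over $\C$. It has $t\le\poly(r)$ unknowns, and $\Delta$ and $\log W$ are at most $2^{\poly(r)}$. So it is solvable modulo some prime $p$ with $\poly(r)$ bits. A solution gives a natural proof of cost at most $r^c$ over $\F_p$, and the argument of (1) applies again.
\end{proof}

\end{document}
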